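\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Irreducibility of the Commuting Matrix Triples Variety up to Size Seventeen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in characteristic zero the variety of commuting triples of $n\times n$ matrices is irreducible for all $n\le 17$. The best published range was $n\le 10$. It follows that all Hilbert and Quot schemes of at most $17$ points on $\mathbf{A}^3$ are irreducible. For arbitrary $n$, we show that a commuting triple $(A,B,C)$ is a limit of simultaneously diagonalizable triples whenever two vectors generate the underlying space under $A$ and $B$.
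\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an algebraically closed field of characteristic zero, and let $\CC_{d,n}$ be the algebraic set of $d$-tuples of commuting matrices in $M_n(F)$. It is irreducible for $d=2$ (\cite{MT}, \cite{Ge}), while for $d\ge4$ it is irreducible exactly when $n\le 3$ (see \cite{Gu}). For $d=3$, the closure $\PP_n$ of the set of simultaneously diagonalizable triples is a component of dimension $n^2+2n$ (see \cite{GS}), called the principal component. The problem of deciding when $\CC_{3,n}=\PP_n$ goes back to Gerstenhaber's paper of 1961.

Guralnick \cite{Gu} showed that $\CC_{3,n}$ is reducible for $n\ge32$, and refinements of his dimension count give $n\ge 29$ (\cite{HO}, \cite{NgS}). Irreducibility has been established one or two sizes at a time: for $n\le4$ in \cite{GS}, for $n=5$ in \cite{HO}, for $n=6$ in \cite{Om}, for $n=7$ in \cite{Ha}, and for $n=8,9,10$ by \v{S}ivic \cite{S}. An unpublished proof for $n=11$ is reported in \cite{JS}. The published proofs put one matrix in Jordan form and construct perturbations of the other two, one Jordan type after another. When all the Jordan blocks have the same size, the pairs to be perturbed are the points of a jet scheme of $\CC_{2,m}$, as studied by Sethuraman and \v{S}ivic \cite{SS}.

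The question matters beyond linear algebra, because Hilbert and Quot schemes of points on $\mathbf{A}^3$ are built from commuting triples. The Hilbert scheme of $n$ points is known to be irreducible for $n\le11$ \cite{DJNT}; see \cite{S2} for a recent account.

Our main result (Theorem \ref{thm:main}) is that $\CC_{3,n}$ is irreducible for all $n\le17$. The sizes $18\le n\le 28$ remain open. The proof does not use the earlier results for small $n$, and it constructs no perturbations. Instead, we show that an extra component of the smallest possible size would have to be large, and then that there is no room for it. The same two estimates give a result valid for every $n$ (Theorem \ref{thm:two}), which extends the theorem of Neubauer and Sethuraman \cite{NS} that triples containing a $2$-regular matrix lie in $\PP_n$.

Several of our tools have well-known antecedents. Adding one point at a time is the method of Ellingsrud and Lehn \cite{EL} on surfaces. Working in the centralizer of one matrix follows \cite{NS} and \cite{SS}. In \S\ref{sub:count} we use the symmetry of geometric rank from \cite{KMZ}, and an isotropy argument of the kind used for Lusztig's nilpotent varieties \cite{Lu}.

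\section{A Lower Bound for the Dimension of a Component}\label{sec:lower}

We identify a commuting triple $(A,B,C)$ with the module $M=F^n$ over the polynomial ring in three variables. We call $M$ \emph{smoothable} if the triple lies in $\PP_n$. Direct sums and duals (that is, transposes) of smoothable modules are smoothable. We write $\m$ for the ideal generated by the variables. For a nilpotent triple, the \emph{socle} of $M$ is the common kernel of the three matrices.

\begin{Proposition}\label{prop:lower}
Let $M$ be a nilpotent triple, and let $v\ne0$ be a socle vector such that $M/Fv$ is smoothable. Let $s$ and $s'$ be the socle dimensions of $M$ and $M/Fv$. Then the dimension of $\CC_{3,n}$ at $M$ is at least
\[ n^2+2n-(s-1)-s'. \]
\end{Proposition}

\begin{proof}
Take $v$ as the first basis vector. The triples preserving $Fv$ have the form
\[ \begin{pmatrix}\lambda_i&u_i\\0&X_i\end{pmatrix},\qquad i=1,2,3. \]
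Let $(X_1,X_2,X_3)$ range over $\PP_{n-1}$, and let the scalars $\lambda_i$ and the rows $u_i$ be arbitrary. This gives an irreducible variety of dimension $n^2+2+3(n-1)$ containing $M$. Put $Y_i=X_i-\lambda_i$. On this variety, commutativity means the vanishing of the three rows
\[ w_1=u_2Y_3-u_3Y_2,\quad w_2=u_3Y_1-u_1Y_3,\quad w_3=u_1Y_2-u_2Y_1. \]
These rows satisfy $w_1Y_1+w_2Y_2+w_3Y_3=0$ identically. At $M$, the linear map $(w_i)\mapsto\sum w_iY_i$ has rank $n-1-s'$. So near $M$, that many of the $3(n-1)$ equations follow from the others. By Krull's theorem, the set of commuting triples preserving $Fv$ has dimension at least $n^2+n+1-s'$ at $M$.

The set of pairs consisting of a commuting triple and an invariant line is a fiber bundle over $\mathbf{P}^{n-1}$. Its dimension at $(M,Fv)$ is therefore at least $n^2+2n-s'$. The fiber over $M$ of its projection to $\CC_{3,n}$ is $\mathbf{P}^{s-1}$, and the result follows.
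\end{proof}

We will mostly use the dual form of this bound.

\begin{Notation}
For a nilpotent triple $M$, put $r=\dim M/\m M$. Let $\epsilon$ be the minimum of $\dim\m M/\m M_1$ over all submodules $M_1\subset M$ of codimension one.
\end{Notation}

\begin{Corollary}\label{cor:lower}
If all submodules of codimension one in $M$ are smoothable, then $\CC_{3,n}$ has dimension at least $n^2+2(n-r)+2-\epsilon$ at $M$.
\end{Corollary}

\begin{proof}
Apply the proposition to the dual of $M$, with $s=r$ and $s'=r-1+\epsilon$.
\end{proof}

\section{An Upper Bound for the Dimension of an Elementary Component}\label{sec:upper}

Throughout this section $n\ge2$, and $Z$ is an \emph{elementary} component of $\CC_{3,n}$. This means that every matrix of every triple in $Z$ has a single eigenvalue. Like any component, $Z$ is stable under conjugation, under the action of $\mathrm{GL}_3$ on the three matrices, and under addition of scalars. Thus $Z\cong Z_0\times F^3$, where $Z_0$ is the irreducible set of nilpotent triples in $Z$. Our goal is to bound
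\[ p=\dim Z_0-n^2 . \]

Fix a general triple $M=(A,B,C)$ of $Z_0$. By this we mean that it lies on no other component of $\CC_{3,n}$, and that the finitely many ranks and dimensions considered below take their generic values. Let $\g$ be the centralizer of $A$ in $M_n(F)$, and let $Z_A\subset\g^2$ be the fiber of $Z_0$ over $A$. Since the group $\g^\times$ is connected, $Z_A$ is irreducible. Moreover,
\begin{equation}\label{eq:p}
p=\dim Z_A-\dim\g .
\end{equation}

\subsection{The Structure of a General Triple}

\begin{Notation}
Put $M'=AM+BM$. For $j\ge0$, put
\[ T_j=A^jM/A^{j+1}M,\qquad K_j=\ker A\cap A^jM,\qquad K_j'=\ker A\cap A^jM'. \]
Then $K_{j+1}\subset K_j'\subset K_j$, and $T_j$ and $K_j$ have the same dimension $m_j$. The space $P_j=K_j/K_{j+1}$ is naturally the kernel of the surjection $A\colon T_j\to T_{j+1}$. We record the Jordan types of $B$ in three arrays, indexed by $i,j\ge0$:
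\[ \alpha_{ij}=\dim\frac{B^iT_j}{B^{i+1}T_j},\qquad
\beta_{ij}=\dim\frac{B^iK_j}{B^{i+1}K_j},\qquad
\gamma_{ij}=\dim\frac{B^iK'_j}{B^{i+1}K'_j}. \]
We write $\alpha^j=(\alpha_{0j},\alpha_{1j},\dots)$ for the $j$-th column, and $\|\alpha^j\|^2$ for the sum of the squares of its entries. Finally, we put
\[ m=m_0,\qquad a_j=\alpha_{0j},\qquad t_j=m_j-a_j . \]
\end{Notation}

Note that $a_0=\dim M/M'$ and $\beta_{00}=\dim(\ker A\cap\ker B)$. Transposition interchanges $\alpha$ and $\beta$. Since $K'_j\subset K_j\subset K_0$, and since $A^jM'$ has codimension $a_j$ in $A^jM$, we have
\begin{equation}\label{eq:gamma}
\gamma_{ij}\le\beta_{ij}\le\beta_{00},\qquad \sum_i\gamma_{ij}=t_j+a_{j+1},\qquad \sum_{i,j}\gamma_{ij}=n-a_0 .
\end{equation}

Both $T_0$ and $K_0$ carry flags with successive quotients $P_j$. We will use the following consequence of the block Toeplitz description of $\g$. The map $\g\to\End T_0\times\End K_0$ has kernel $A\g$. Its image, of dimension $m^2$, consists of all pairs of flag-preserving maps that induce the same map on every $P_j$.

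\begin{Lemma}\label{lem:J}
The common centralizer of $A$ and $B$ is a local algebra. Every element $\eta$ of its radical $J$ has the following properties.
\begin{enumerate}
\item It acts as zero on every $P_j$.
\item It maps the kernel of $B$ on $T_j$ into $BT_j$.
\item If $B^w=0$ on $T_0$, then $B^{w-1}\eta=0$ on $T_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The commuting triples $(A,B,\eta)$ form an irreducible set containing $M$, so they all lie in $Z$. Hence each such $\eta$ has one eigenvalue, and the algebra is local. For $\eta\in J$ and $\lambda\in F$, the triples $(A+\lambda\eta,B,\eta)$ and $(A,B+\lambda\eta,\eta)$ lie in $Z_0$. By generality,
\[ \rank(u+\lambda\eta)^w\le\rank u^w\qquad\text{for all }\lambda\text{ and }w, \]
where $u$ is either $A$ acting on $M$ or $B$ acting on $T_j$. Differentiating at $\lambda=0$ shows that $u^{w-1}\eta$ maps $\ker u^w$ into $\im u^w$. All three assertions are cases of this inclusion.
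\end{proof}

Since $B\in J$ kills $P_j$, there are surjections $T_j\to T_{j+1}\to BT_j$. Therefore
\begin{equation}\label{eq:inter}
\alpha_{ij}\ge\alpha_{i,j+1}\ge\alpha_{i+1,j}.
\end{equation}

\begin{Corollary}\label{cor:side}
Either $a_0=a_1$ or $\beta_{00}=\beta_{01}$.
\end{Corollary}

\begin{proof}
Otherwise there are vectors $u\in\ker A$ outside $M'$ and $w\in\ker A\cap\ker B$ outside $AM$. A map of rank one that kills $M'$ and sends $u$ to $w$ then lies in $J$ and is nonzero on $P_0$.
\end{proof}

\begin{Notation}
Let $\fa$ be the image of $J$ in $\End(M/M')$. Let $e=a_0-r$ be the rank of $C$ on $M/M'$; by generality it is the largest rank occurring in $\fa$. Let $\mu$ be the last nonzero entry of $\alpha^0$. For $1\le q\le a_0$, let $j(q)$ be the largest $j$ with $a_j\ge q$. Put
\[ V=\sum_{q=\mu+1}^{a_0}\alpha_{1,j(q)},\qquad W=\dim\fa-2e+\epsilon . \]
\end{Notation}

\begin{Lemma}\label{lem:V}
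We have $\dim\fa\le V$.
\end{Lemma}

\begin{proof}
The duals $U_j=(T_j/BT_j)^*$ form a decreasing chain of subspaces of $U_0=(M/M')^*$, with $\dim U_j=a_j$. By Lemma \ref{lem:J}(2), the transposes of the elements of $\fa$ map $U_j$ into a fixed space of dimension $\alpha_{1j}$. By Lemma \ref{lem:J}(3), they all kill a fixed subspace of dimension $\mu$. Extend a basis of this subspace to a basis of $U_0$ by successively choosing vectors $f_q\in U_{j(q)}$, for $q=\mu+1,\dots,a_0$. An element of $\fa$ is determined by the images of the $f_q$ under its transpose, which gives the bound.
\end{proof}

\begin{Lemma}\label{lem:eps}
Put $\ell=\dim\m M/\m^2M$. Then $\epsilon\le3$ and $r\epsilon\le\ell\le\min(m,2r+e)$. If $e\ge1$ and $\ell\le2r$, then $\epsilon\le1$.
\end{Lemma}

\begin{proof}
The images of $AM$ and $M'$ in $\m M/\m^2M$ have dimensions at most $r$ and $2r$. Their codimensions are at most $m-r$ and $e$. This bounds $\ell$.

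Let $g_1,\dots,g_r$ generate $M$, and let $L_i$ be the span of $Ag_i,Bg_i,Cg_i$ in $\m M/\m^2M$. Each $L_i$ has dimension at least $\epsilon$ modulo the sum of the others. Hence $\epsilon\le3$, and for every $i$,
\[ \ell\ge\dim L_i+(r-1)\epsilon\ge r\epsilon . \]
It remains to see that some $L_i$ has dimension $3$ when $e\ge1$. If not, a general linear change of the three matrices gives $Cg_i\in AM+BM+\m^2M$ for all $i$. By Nakayama's lemma, the new triple has $\dim M/(AM+BM)=r<a_0$. This contradicts generality.
\end{proof}

\begin{Corollary}\label{cor:W}
The number $W$ satisfies:
\begin{enumerate}
\item[(W1)] $W\le\max(V,2)$;
\item[(W2)] $W\le1$ if $V=0$ and $t_0<a_0$;
\item[(W3)] $W\le\max(V-1,1)$ if $t_0\le a_0-2$;
\item[(W4)] $W\le4$ if $a_0=5$, $t_0\le3$, and $V\le6$.
\end{enumerate}
\end{Corollary}

\begin{proof}
If $e=0$, then $\fa=0$ and $W=\epsilon\le\min(2,m/a_0)$, which gives all four statements. If $e\ge1$, then $V\ge1$, so (W2) is vacuous.

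If $e\ge2$, then $W\le V-1$. In (W4), either $e=2$ and $\epsilon\le 8/3$, or $e\ge3$; both give $W\le 4$.

Let $e=1$. If $r=1$, then $\dim\fa\le1$ and $W\le2$. If $r\ge2$, then $\epsilon\le2$ and $W\le V$. If $t_0\le a_0-2$, then $m\le2r$, so $\epsilon\le1$ and $W\le\dim\fa-1$. This gives (W3). It also gives (W4), because a linear space of $5\times5$ matrices of rank at most one has dimension at most $5$.
\end{proof}

\subsection{The Dimension Count}\label{sub:count}

For integers $c$ and $c'$, put
\[ g(c,c')=cc'-\min(c,c') \]
if both are positive, and $g(c,c')=0$ otherwise. This function is nondecreasing in each variable. For $c\ge1$ it is at least $(c-1)c'$ and at least $c(c'-1)$. For $c\ge0$ it increases by at most $c$ when $c'$ increases by one.

\begin{Theorem}\label{thm:upper}
For every $j\ge0$,
\[ p\le\sum_{i,k}\alpha_{ik}\gamma_{ik}-\frac{\|\alpha^0\|^2+\|\beta^0\|^2}{2}+\dim\fa
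-g\big(a_{j+1}-\alpha_{1j},\ \gamma_{0,j+1}-\gamma_{1j}\big). \]
\end{Theorem}

The last term will come from the following lemma.

\begin{Lemma}\label{lem:iso}
Let $\mathcal N$ be the set of pairs of linear maps $\psi\colon T_j\to K_{j+1}$ and $\xi\colon K_{j+1}\to T_j$ such that $\xi\psi$ is nilpotent and
\begin{equation}\label{eq:moment}
\tr\big(\xi(X\psi-\psi X)\big)=0\qquad\text{for all }X\in\g .
\end{equation}
Then the $1$-form $\theta=\tr(\xi\,d\psi)$ vanishes on every smooth subvariety of $\mathcal N$.
\end{Lemma}

\begin{proof}
By the description of $\g$ above, (\ref{eq:moment}) implies that $\xi\psi$ and $\psi\xi$ preserve the flags of $T_j$ and $K_{j+1}$. It also implies that they induce the same map on $P_k$ for each $k>j$. Fix a complete flag in each $P_k$. This determines complete flags in $T_j$ and $K_{j+1}$. Let $\mathcal N_0\subset\mathcal N$ be the set where $\xi\psi$ and $\psi\xi$ are strictly triangular for these flags. Since $\g^\times$ maps onto $\prod\mathrm{GL}(P_k)$, we have $\mathcal N=\g^\times\cdot\mathcal N_0$.

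The product of the two Borel groups has finitely many orbits on $\Hom(T_j,K_{j+1})$. The set $\mathcal N_0$ lies in the union of their conormal bundles, on each of which $\theta$ vanishes. The form $\theta$ is $\g^\times$-invariant, and by (\ref{eq:moment}) it vanishes along the orbits in $\mathcal N$. So its pullback vanishes on every smooth subvariety of $\g^\times\times\mathcal N_0$. The lemma follows by generic smoothness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\mathcal Y$ be the set of elements of $\g$ that act as zero on all $P_k$ and have the same arrays $\alpha,\beta,\gamma$ as $B$. It is a union of cosets of $A\g$. Indeed, the space $M'$ and the actions on $T_k$ and $K_k$ are constant on each coset.

A nilpotent conjugacy class meets the strictly upper triangular matrices in a set of half its dimension \cite{Sp}. The classes of $B$ on $T_0$ and $K_0$ have dimensions $m^2-\|\alpha^0\|^2$ and $m^2-\|\beta^0\|^2$. Therefore
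\begin{equation}\label{eq:Y}
\dim\mathcal Y\le\dim\g-\tfrac12\big(\|\alpha^0\|^2+\|\beta^0\|^2\big).
\end{equation}
The fiber of $Z_A$ over $B$ is $J$, and $\dim J=\dim\fa+\dim\Hom_{F[A,B]}(M,M')$.

Fix a coset $B_0+A\g\subset\mathcal Y$ with its space $M'$, and put $H=\Hom_{F[A]}(M,M')$. Write $c=a_{j+1}-\alpha_{1j}$ and $c'=\gamma_{0,j+1}-\gamma_{1j}$. In view of (\ref{eq:p}) and (\ref{eq:Y}), it is enough to prove that
\begin{multline}\label{eq:coset}
\dim\{(X,\eta)\in\g\times H:[B_0+AX,\eta]=0\}\\
\le\dim\g+\sum_{i,k}\alpha_{ik}\gamma_{ik}-g(c,c').
\end{multline}

Filter $H$ by the subspaces $H_k=\{\eta:A^{k+1}\eta=0\}$, with $H_{-1}=0$. Restriction to $A^kM$ embeds $H_k/H_{k-1}$ in $\Hom(T_k,K_k')$. These embeddings are isomorphisms, because $\dim H=\sum_k\dim T_k\dim K'_k$. The commutator with $B_0+AX$ preserves the filtration. Its kernel on the $k$-th quotient is $\Hom_{F[B_0]}(T_k,K_k')$, of dimension $\sum_i\alpha_{ik}\gamma_{ik}$. Hence its kernel on $H$ has dimension at most
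\begin{equation}\label{eq:ker}
\sum_{i,k}\alpha_{ik}\gamma_{ik}-\rank\partial_X ,
\end{equation}
where $\partial_X$ is the connecting map for $H_{j+1}/H_{j-1}$:
\[ \partial_X\colon\Hom_{F[B_0]}(T_{j+1},K'_{j+1})\longrightarrow
\Hom(T_j,K_j')\big/[B_0,\Hom(T_j,K'_j)] . \]
This proves (\ref{eq:coset}) unless $c$ and $c'$ are both positive, which we now assume.

Every $B_0$-linear map $\xi\colon K_j'\to T_j$ defines, through the trace, a functional on the target of $\partial_X$. For $\phi$ in the source, put $\psi=\phi A\colon T_j\to K_{j+1}$. Since $[AX,\eta]=[X,A\eta]$, we have
\begin{equation}\label{eq:pair}
\langle\xi,\partial_X\phi\rangle=\langle\xi,\partial_0\phi\rangle+\tr\big(\xi(X\psi-\psi X)\big).
\end{equation}

The natural maps
\[ \ker(B_0|T_j)\to T_{j+1}/B_0T_{j+1},\qquad \ker(B_0|K'_{j+1})\to K_j'/B_0K_j' \]
have ranks at least $c$ and $c'$. Indeed, the image of $\ker(B_0|T_j)$ in $T_j/B_0T_j$ has codimension $\alpha_{1j}$, and $\ker B_0\cap B_0K'_j$ has dimension $\gamma_{1j}$. Let $B_0$ act as zero on $F^c$ and $F^{c'}$. We can then choose $B_0$-linear maps
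\[ \iota\colon F^c\to T_j,\quad \pi\colon T_{j+1}\to F^c,\quad
\iota'\colon F^{c'}\to K'_{j+1},\quad \pi'\colon K_j'\to F^{c'} \]
with $\pi A\iota=1$ and $\pi'\iota'=1$. For $f\colon F^c\to F^{c'}$ and $f'\colon F^{c'}\to F^c$, substitute $\phi=\iota'f\pi$ and $\xi=\iota f'\pi'$ in (\ref{eq:pair}). The result is $\omega_0(f,f')+\omega(X,f,f')$, with $\omega_0$ bilinear and $\omega$ trilinear.

Consider the cone $\Lambda=\{(f,f'):\omega(\cdot,f,f')=0\}$. Its subset where $f'f$ is nilpotent embeds in $\mathcal N$, and $\theta$ pulls back to $\tr(f'\,df)$. By Lemma \ref{lem:iso}, this subset is isotropic in a symplectic space of dimension $2cc'$. It therefore has dimension at most $cc'$. It is cut out of $\Lambda$ by the homogeneous equations $\tr\big((f'f)^w\big)=0$ for $1\le w\le\min(c,c')$. Thus $\Lambda$ has codimension at least $g(c,c')$.

For a trilinear form, the codimension of the set of pairs on which it vanishes identically in the remaining variable does not depend on the choice of that variable \cite[\S3]{KMZ}. So $\{(X,f):\omega(X,f,\cdot)=0\}$ has codimension at least $g(c,c')$. The same holds for
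\[ \{(X,f):\omega_0(f,\cdot)+\omega(X,f,\cdot)=0\}, \]
whose asymptotic cone lies in the preceding set. It follows that the set of $X$ with $\rank\partial_X=\rho$ has codimension at least $g(c,c')-\rho$ in $\g$. Together with (\ref{eq:ker}), this proves (\ref{eq:coset}).
\end{proof}

\section{Irreducibility of $\CC_{3,n}$ for $n\le17$}\label{sec:main}

Suppose that $n$ is the least size for which $\CC_{3,n}$ is reducible, and let $Z\ne\PP_n$ be a component. A triple containing a matrix with two eigenvalues is a direct sum of smaller triples, so it is smoothable. Hence $Z$ is elementary, and we may use the notation of Section \ref{sec:upper}. Corollary \ref{cor:lower} gives
\begin{equation}\label{eq:low}
p\ge2(n-r)-1-\epsilon .
\end{equation}
We first turn our two bounds into a numerical condition on $\alpha$. We then show that this condition cannot hold for $n\le17$.

\begin{Notation}\label{not:num}
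After transposing if necessary, we may assume that $\beta_{00}\ge a_0$. By Corollary \ref{cor:side}, we may also assume that $a_0=a_1$ if equality holds. Put
\[ a=a_1,\qquad t=t_0,\qquad k=a_0-a,\qquad d=\beta_{00}-a . \]
If $k>0$, then $a_0<\beta_{00}=\beta_{01}\le m_1$. Thus
\begin{equation}\label{eq:d}
0\le d\le t,\qquad\text{and either}\quad k=0\quad\text{or}\quad k<d\le t_1 .
\end{equation}
For $j\ge0$, put $y_j=\min(a+d,\,t_j+a_{j+1})$ and $u_j=t_j+a_{j+1}-y_j$. In particular $u_0=t-d$. Finally, put
\begin{gather*}
S=\sum_{j\ge1}\big((a_j-2)y_j+(\alpha_{1j}-2)u_j\big),\\
G_j=g(a_{j+1}-\alpha_{1j},\ y_{j+1}-u_j),\qquad G=\max_jG_j .
\end{gather*}
\end{Notation}

\begin{Lemma}\label{lem:t}
We have $t\ge1$.
\end{Lemma}

\begin{proof}
Suppose that $t=0$. Then $k=0$, $m_1=m$, and $B$ is zero on $T_0$ and $K_0$. So $B\in A\g$. By generality and the symmetry between $B$ and $C$, we get $Z_A\subset(A\g)^2$.

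An element of $A\g$ is uniquely of the form $YA$ with $Y\in\End_{F[A]}(AM)$. Two such elements commute exactly when the corresponding maps $Y$ commute on $A^2M$. Put $\g'=\End_{F[A]}(A^2M)$. Restriction from $\End_{F[A]}(AM)$ to $\g'$ has a kernel of dimension $m^2$, and $\dim\g=\dim\g'+2m^2$. Since $\CC_{3,n-2m}$ is irreducible, the commuting pairs in $\g'$ form a set of dimension at most $\dim\g'+2(n-2m)$. Therefore $p\le2(n-2m)$.

On the other hand $r=m$, so $\epsilon\le1$ by Lemma \ref{lem:eps}, and (\ref{eq:low}) gives $p\ge2(n-m)-2$. Hence $m=1$. But then $B$ and $C$ are polynomials in $A$, and $M$ is smoothable.
\end{proof}

\begin{Lemma}\label{lem:ineq}
We have $S-G+W\ge2a+2t+d-1$.
\end{Lemma}

\begin{proof}
By (\ref{eq:gamma}), $n-r=e+\sum\gamma_{il}$. Thus (\ref{eq:low}) and Theorem \ref{thm:upper} give, for each $j$,
\begin{multline}\label{eq:both}
\sum_{i,l}(\alpha_{il}-2)\gamma_{il}-\tfrac12\big(\|\alpha^0\|^2+\|\beta^0\|^2\big)\\
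-g(a_{j+1}-\alpha_{1j},\,\gamma_{0,j+1}-\gamma_{1j})+W\ge-1 .
\end{multline}
The terms with $l=0$, together with the two norms, add up to
\[ -2m-\tfrac12\|\alpha^0-\beta^0\|^2+\sum_i(2-\alpha_{i0})(\beta_{i0}-\gamma_{i0}). \]
Let $\nu$ be the sum of the $\beta_{i0}$ over those $i$ with $\alpha_{i0}=0$. Since $\sum_i(\beta_{i0}-\gamma_{i0})=k$, the last sum in the display is at most $k+\nu$. Since $\alpha^0$ and $\beta^0$ have the same total,
\[ \tfrac12\|\alpha^0-\beta^0\|^2\ge\sum_i\max(\beta_{i0}-\alpha_{i0},0)\ge d-k+\nu . \]
These terms therefore contribute at most $-2m+2k-d=-2a-2t-d$.

Now put $w_l=y_l-\gamma_{0l}$, which is nonnegative by (\ref{eq:gamma}). We have $w_0=0$: if $k=0$ then $K_0'=K_0$, and otherwise $\beta_{00}=\beta_{01}\le\gamma_{00}$. The terms of (\ref{eq:both}) with $l\ge1$ add up to at most
\[ S-\sum_{l\ge1}(a_l-\alpha_{1l})w_l . \]
The value of $g$ in (\ref{eq:both}) is at least $G_j-c(w_j+w_{j+1})$, where $c=a_{j+1}-\alpha_{1j}$. By (\ref{eq:inter}), $0\le c\le a_l-\alpha_{1l}$ for $l=j$ and $l=j+1$. The lemma follows.
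\end{proof}

The next lemma is purely numerical. Apart from one marked case, its proof uses only (\ref{eq:inter}), (\ref{eq:d}), $t\ge1$, and (W1)--(W4).

\begin{Lemma}\label{lem:num}
If $n\le17$, then
\begin{equation}\label{eq:goal}
S-G+W\le2a+2t+d-2 .
\end{equation}
\end{Lemma}

\begin{proof}
By (\ref{eq:inter}) we have $t_{j+1}\le t_j\le m_{j+1}$. Put $\tau=\sum_{j\ge2}m_j$ and $b=t_1+\tau$. Then
\[ \tau\ge t_1,\qquad b=\sum_{j\ge1}(y_j+u_j)\le17-2a-k-t . \]
The $q$-th term of $V$ is at most $\min(q-1,\alpha_{10})$. If $t_1=0$, then $k=0$ and $V=0$.

\medskip
\noindent\emph{Case 1: $a\le2$.} Here $S\le0$ and $W\le\max(2k+1,2)\le2t$. This suffices, since $t\ge1$ forces $a\ge1$.

\medskip
\noindent\emph{Case 2: $a=3$.} The right side of (\ref{eq:goal}) is $4+2t+d$. We have $S\le b$. If the terms $q=2,3$ of $V$ add up to $3$, then $j(2)>j(3)$, and column $j(2)$ shows that $S\le b-1$. Hence
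\begin{equation}\label{eq:three}
S+W\le b+2+k\alpha_{10}\le13-k-t+k\alpha_{10}.
\end{equation}

Suppose that $k=1$, so $d\ge2$. If $t\ge3$, then (\ref{eq:three}) gives $S+W\le12$. If $t=2$, it also gives $S+W\le12$, and $G_0\ge g(1,3)=2$. Both suffice. If $k\ge2$, the bound on $n$ forces $d=3$ and the columns $(5,3),(3,3),(3)$. Then $S+W\le12$ again.

Now let $k=0$. For $t\ge3$, (\ref{eq:three}) suffices. For $t\le2$ we have $V\le2$, and so $W\le t$. Put $h=j(3)$. If $h=1$, then $S\le t+2$ and we are done. So let $h\ge2$.
\begin{itemize}
\item If $t_1=0$, then $W\le1$. Either $h=2$ and $S\le5$, or $G_1=6$ and $S\le10$.
\item If $t_1\ge1$ and $d\ge1$, then $S+W\le11$. For $t=1$ we have $G_0\ge g(2,4)=6$, and for $t=2$ we have $G_0\ge g(1,3)=2$.
\item If $t_1\ge1$, $d=0$, and $h=2$, then $S\le4+t$.
\item Let $t_1\ge1$, $d=0$, and $h\ge3$. Each column with $1\le j<h$ and $t_j\ge1$ contributes at least $2$ less to $S$ than to $b$. For $t=2$, either $V=0$ and $S\le7$, or $t_2\ge1$ and $S\le5$. For $t=1$ we have $G_0=2$. Moreover $S\le7$, unless $t_2=0$ and $h\ge4$; in that event $S\le8$ and $G_2=6$.
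\end{itemize}
In each instance (\ref{eq:goal}) holds.

\medskip
From now on $a\ge4$. Let $R$ be the part of $S$ with $j\ge2$, so that
\[ S=(a-2)y_1+(\alpha_{11}-2)u_1+R,\qquad R\le\max(a_2-2,0)\,(\tau-a_2). \]
If $a=a_2=4$, $t_1=0$, and $a_3\ge2$, then $\tau\le 8$ gives
\[ S-G_1\le8-a_3+(a_3-2)a_4\le6 . \]
Since $W\le2$, this proves (\ref{eq:goal}). We exclude this configuration below.

\medskip
\noindent\emph{Case 3: $a\ge4$ and $k\ge1$.} The bound on $n$ forces $k=1$, $d=t_1=2$, $a\le5$, and $\tau\le14-2a-t$.

If $t=2$, then $G_0\ge(a-2)(y_1-1)$, $R\le1$, and $V\le2a$. So $S-G+W\le3a-1\le2a+4$.

If $t\ge3$, then $a=4$, $\tau\le3$, $S\le4+2a_2$, and $V\le t+2(4-a_2)$. So $S+W\le12+t$. This suffices for $t\ge4$. For $t=3$ we also have $G_0\ge g(1,2)=1$.

\medskip
\noindent\emph{Case 4: $a\ge4$, $k=0$, and $t=1$.} The right side of (\ref{eq:goal}) is $2a+d$. From $G_0\ge(a-2)(y_1-1+d)$ and (W3), we get
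\[ S-G\le(a-2)(1-d)-u_1+R,\qquad W\le a-2 . \]
This suffices if $R\le4$. Otherwise $\tau\ge7$ and $a=4$. If $t_1=0$, then $a_2=3$, $R=5$, and $W\le1$. If $t_1=1$, then $\tau=7$, $a_2=4$, and $t_2+a_3=3$. In that case $R=6$, $V\le2$, $W\le1$, and $u_1+d\ge1$. In both cases $S-G+W\le8$.

\medskip
\noindent\emph{Case 5: $a\ge4$, $k=0$, and $t=2$.} Here $\tau\le15-2a-t_1$, and (W3) applies. Since $G_0\ge(a-3)(y_1-2+d)$, it suffices to show that
\[ y_1-(2-\alpha_{11})u_1+R+W\le8+2d . \]
If $t_1=0$, then $y_1+R\le7$ and $W\le1$. So let $t_1\ge1$.

For $a\ge5$ the possibilities are as follows; the last line uses (W4).
\[
\begin{array}{c|c|c|c|c}
a&t_1&a_2&y_1+R\le&W\le\\\hline
6&1&\le2&3&4\\
5&1&\le4&5&3\\
5&2&3&5&3\\
5&2&\le2&4&4
\end{array}
\]

Let $a=4$, so that $y_1\le4+d$. Either $\alpha^0=(4,2)$ and $V$ has two terms, or $\alpha^0=(4,1,1)$ and $V\le3$. If $a_2\le2$, then $R\le0$ and $W\le3$. If $a_2\ge3$, then $\alpha_{12}\le1$, so $V\le3$ and $W\le2$. We are then done unless $R\ge3$, which forces $t_1=1$ and $\tau=6$.
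\begin{itemize}
\item If $a_2=3$, the columns after $\alpha^1$ are $(3),(3)$ or $(3,1),(2)$. So $R=3$ and $W\le1$.
\item If $a_2=4$, then $R\le4$ and $y_1-u_1\le3+2d$. For $\alpha^0=(4,2)$ we have $W\le1$. For $\alpha^0=(4,1,1)$ we have $G_0\ge2(y_1-2+d)$, which exceeds the estimate used above by at least $2$.
\end{itemize}

\medskip
\noindent\emph{Case 6: $a\ge4$, $k=0$, and $t\ge3$.} Here $b\le14-2a$, and it suffices to show that $S-G+W\le2a+4+d$. If $t_1=0$, then $W\le2$, while $S\le10$ for $a=4$ and $S\le12$ for $a\ge5$. So let $t_1\ge1$.

Suppose that $a\ge5$. If $t_1=1$, then
\[ S+W\le(a-2)(1+a_2)+a-a_2\le14 . \]
If $t_1\ge2$, then $t=3$, the columns after $\alpha^0$ are $(5,2),(2)$, and $S=12$. For $\alpha^0=(5,3)$ we have $W\le3$ and $G_0\ge1$. For $\alpha^0=(5,2,1)$ we have $W\le4$ by (W4), and $G_0\ge2$.

Suppose that $a=4$ and $t_1\le2$.
\begin{itemize}
\item If $a_2\le2$, then $S\le8$ and $V\le5$. If $V=5$, the columns are $(4,2,1)$, $(4,2)$, $(2,1)$, $(1)$, and $G_0\ge1$.
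\item If $a_2=3$ and $t_1=1$, then $S+W\le11+R$ and $R\le2$. If $R=2$, then $G_1=2$.
\item If $a_2=3$ and $t_1=2$, then $R\le1$ and $W\le2$. So $S+W\le11+2\min(d,1)$.
\item If $a_2=4$, then $V=0$ and $W\le t-2$. So $S+W\le2b-2u_1+t-2\le13-2u_1$, and $u_1+d\ge1$.
\end{itemize}

There remains $a=4$ and $t_1=3$, with columns $(4,3),(4,3),(3)$. This is the one case in which we return to the matrices. Here $A^3=0$, so by generality $(A+\lambda B)^3=0$ for all $\lambda$. Thus $A^2B=AB^2=0$, and $B$ kills the six-dimensional space $K_1'=AM'$. Hence $\beta_{00}\ge6$, that is, $d\ge2$. Now $S=12$, $W\le3$, and $G_0\ge4$, which completes the proof.
\end{proof}

Lemmas \ref{lem:ineq} and \ref{lem:num} contradict each other when $n\le17$. We have proved:

\begin{Theorem}\label{thm:main}
For $n\le17$, the variety $\CC_{3,n}$ is irreducible, of dimension $n^2+2n$.
\end{Theorem}

\begin{Corollary}
Let $n\le17$. For every $r\ge1$, the Quot scheme of length $n$ quotients of $\mathcal O_{\mathbf A^3}^{\oplus r}$ is irreducible, of dimension $(r+2)n$. In particular, the Hilbert scheme of $n$ points on $\mathbf A^3$ is irreducible.
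\end{Corollary}

\begin{proof}
The commuting triples together with $r$ generating vectors form a nonempty open subset of $\CC_{3,n}\times(F^n)^r$. This subset is a principal $\mathrm{GL}_n$-bundle over the Quot scheme \cite[Proposition 3.7]{JS}.
\end{proof}

\begin{Remark}
Inequality (\ref{eq:goal}) cannot be extended to $n=18$ from these constraints alone. For the columns $(4,1),(4,1),(4),(4)$ and $d=0$ we have $S-G=9$, while its right side is $8$. This is a limitation of our estimates, and says nothing about the reducibility of $\CC_{3,18}$.
\end{Remark}

\section{A Result for All $n$ when $F^n$ Has Two Generators over $F[A,B]$}

Proposition \ref{prop:lower} requires only one quotient of $M$ to be smoothable. We can therefore run the induction inside an open class of modules that is closed under quotients.

\begin{Theorem}\label{thm:two}
Let $n$ be arbitrary, and let $(A,B,C)\in\CC_{3,n}$. If $F^n$ is generated by two vectors as an $F[A,B]$-module, then $(A,B,C)\in\PP_n$.
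\end{Theorem}

\begin{proof}
Take a counterexample with $n$ minimal, and a component $Z$ containing it. The hypothesis is an open condition, and it passes to quotient modules, hence to direct summands. So $Z$ is elementary. A general $M\in Z_0$ has $a_0\le2$, and all its proper quotients are smoothable. If $a_0=1$, then $C$ is a polynomial in $A$ and $B$, and $M$ is smoothable because $\CC_{2,n}$ is irreducible. So $a_0=2$.

Put $\sigma=\beta_{00}$. We have
\[ \sum\alpha_{ij}\gamma_{ij}\le2(n-2),\qquad \|\alpha^0\|^2\ge m+2,\qquad \|\beta^0\|^2\ge m+\sigma^2-\sigma . \]
Theorem \ref{thm:upper} therefore gives $p\le2n-5-m-\binom\sigma2+\dim\fa$. By Lemma \ref{lem:V}, $\dim\fa\le\min(1,m-2)$.

Let $r^*$ and $\epsilon^*$ be the numbers $r$ and $\epsilon$ for the dual of $M$. Corollary \ref{cor:lower}, applied to the dual, gives $p\ge2(n-r^*)-1-\epsilon^*$. Hence
\[ 2r^*+\epsilon^*\ge4+m+\binom\sigma2-\dim\fa . \]
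By Lemma \ref{lem:eps}, either $r^*=\sigma$ and $\epsilon^*\le\min(2,m/\sigma)$, or $r^*<\sigma$ and $\epsilon^*\le3$. If $m\ge2\sigma$, the left side is at most $2\sigma+2$ and the right side is at least $2\sigma+3$. If $m<2\sigma$, the left side is at most $2\sigma+1$ and the right side is at least $6+\binom\sigma2>2\sigma+1$. Either way we have a contradiction.
\end{proof}

\begin{Corollary}
A finite subscheme of $\mathbf A^3$, of any length, is smoothable in $\mathbf A^3$ if near each of its points it lies on a surface of multiplicity at most two at that point.
\end{Corollary}

\begin{proof}
By Weierstrass preparation, each of its local rings is generated by $1$ and $z$ over $F[x,y]$, for suitable linear coordinates $x,y,z$. So its triple of multiplication matrices lies in $\PP_n$. Having a cyclic vector is an open condition, and simultaneously diagonalizable triples with a cyclic vector define reduced subschemes.
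\end{proof}

\end{document}
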